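\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\bR}{\overline R}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Sq}{\operatorname{Sq}}

\title{Whitehead torsion and the existence of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

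\begin{abstract}
Lens spaces carry bumpy Finsler metrics, arbitrarily close to the round one, with only finitely many prime closed geodesics. We show that this is not a property of their homotopy type. In every odd dimension $n\ge 13$ there are manifolds h-cobordant to lens spaces on which every bumpy Finsler metric of reversibility at most $1+\frac{1}{150n^2}$ has infinitely many prime closed geodesics. The geodesics are forced by the trace of the Whitehead torsion, through the failure of invariance of the string coproduct.
\end{abstract}

\maketitle

\section*{Introduction}

The closed geodesics of a closed manifold $M$ are the critical points of the energy on its free loop space $\La M$. Theorems that produce infinitely many of them, starting with that of Gromoll and Meyer \cite{GM}, use the homotopy type of $\La M$. For Riemannian metrics, the case of spheres was recently settled in \cite{OAI}, and that of finite fundamental group in \cite{Fin1,Fin2}. For Finsler metrics the answer is different. Recall that the \emph{reversibility} of a Finsler metric $F$ is the maximum of $F(-\xi)/F(\xi)$, and that $F$ is \emph{bumpy} if all its closed geodesics are nondegenerate. Katok \cite{Ka,Z2} found bumpy metrics on odd spheres $S^n$, with reversibility arbitrarily close to $1$, that have only $n+1$ prime closed geodesics. They are invariant under a maximal torus, and descend to every lens space.

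One structure on $H_*(\La M)$ is known to see more than the homotopy type of $M$. This is the string coproduct $\vee$ of Sullivan \cite{Su}, which Goresky and Hingston \cite{GH} developed as a tool for closed geodesics. Naef \cite{Na} discovered that it is not homotopy invariant. For a degree $1$ homotopy equivalence $f:L\to M$, the defect is
\begin{equation}\label{eq:naef}
\vee_M(f_*z)-f_*(\vee_Lz)=\overline\Delta(T_f)\wedge f_*z-f_*z\wedge\overline\Delta(T_f).
\end{equation}
Here $\wedge$ is the Chas--Sullivan product, $\overline\Delta(\ga)=(\ga,\ga^{-1})$, and $T_f\in H_1(\La M,M)$ is the Dennis trace of the Whitehead torsion of $f$. This is a theorem of Naef and Safronov \cite[Thm A]{NS}, up to conventions for signs and orientations of loops that will not matter here. Versions with geometric obstruction classes are due to Kenigsberg--Porcelli \cite{KP} and Wahl \cite{Wa}.

It is natural to ask whether this extra information has any effect on closed geodesics. We show that it can decide whether there must be infinitely many.

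\begin{Th}\label{thm:A}
Let $n\ge 13$ be odd, and let $L$ be an $n$-dimensional lens space with fundamental group $\Z/q$, where $q$ is a power of $2$ that is large enough in terms of $n$. There are infinitely many pairwise non-homeomorphic smooth manifolds $M$, h-cobordant to $L$, on which every bumpy Finsler metric of reversibility at most $1+\frac1{150n^2}$ has infinitely many prime closed geodesics.
\end{Th}

The manifolds $M$ and $L$ are both covered by the standard sphere, and their free loop spaces are $O(2)$-equivariantly homotopy equivalent. The conclusion fails for $L$, by Katok's examples. So no argument that uses only these data can prove Theorem~\ref{thm:A}. To our knowledge, it is the first theorem giving infinitely many closed geodesics that is true for one manifold and false for a homotopy equivalent one. Earlier results on bumpy Finsler space forms, such as \cite{DLW,LLX}, give finite lower bounds, as they must in the presence of Katok's metrics. The question of which manifolds carry Reeb flows with finitely many closed orbits is discussed in \cite[Sec 9]{AM}.

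The torsion enters through the following result, which has no reversibility assumption. We write $P$ for the cover of $M$ with fundamental group $\Z/2$.

\begin{Th}\label{thm:B}
Let $n\ge5$ be odd and let $K\ge 0$. Let $L$ be an $n$-dimensional lens space with fundamental group $\Z/q$, where $q$ is a power of $2$ that is large enough in terms of $n$ and $K$. There are infinitely many pairwise non-homeomorphic smooth manifolds $M$, h-cobordant to $L$, with the following property. If a bumpy Finsler metric on $M$ has $n+1$ non-contractible prime closed geodesics of index at most $K$ in the cover $P$, then it has infinitely many prime closed geodesics.
\end{Th}

Here is the idea. Suppose that there are only finitely many prime closed geodesics. Smith theory shows that no cancellation occurs in the Morse theory of the non-contractible loops. By Dirichlet's box principle, some class $g\in\Z/q$ contains very short iterates of half of the $n+1$ given geodesics. Together, these two facts give an $n$-dimensional family of very short loops in the class $g$, whose basepoints cover $M$ with odd degree. A very short loop cannot be cut into two loops in typical homotopy classes, so most components of the coproduct of this family vanish. By \eqref{eq:naef}, this nearly determines $T_f$, and most Whitehead torsions have a different trace. To deduce Theorem~\ref{thm:A}, we show that an almost reversible metric always has the required $n+1$ geodesics.

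The use of Smith inequalities on filtered homology to count periodic orbits goes back to Shelukhin \cite{Sh} and to \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. The reversal of loops and the cohomology of the Grassmannian are classical tools for Riemannian metrics \cite{Kl}, and the reversal also underlies \cite{OAI}. We do not know whether Theorem~\ref{thm:A} holds for degenerate metrics, or without a bound on the reversibility. The manifolds $M$ are found by counting.

\medskip

\noindent\emph{Organization of the paper.} Section~\ref{sec:perfect} shows the absence of cancellation, and Section~\ref{sec:rev} finds $n+1$ prime closed geodesics for almost reversible metrics. Section~\ref{sec:short} constructs the family of short loops. In Section~\ref{sec:proof} we compute its coproduct and prove Theorems~\ref{thm:A} and~\ref{thm:B}. Appendix~\ref{app} contains a uniform bound on the lifetime of classes in the length filtration.

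\section{Non-contractible loops in a homotopy projective space}\label{sec:perfect}

Throughout the paper, $n\ge5$ is odd, $m=n-1$ and $N=\frac{n+1}2$. Coefficients are in $\F$ unless stated otherwise. Closed geodesics are oriented and are counted up to rotation. Iterates are counted separately, unless we say ``prime''. For a space $Y$ of $H^1$-loops, $Y^t$ is the subspace where the square root of the energy is less than $t$. We use the standard Morse theory of the Finsler energy \cite{Ra}, and two consequences of Bott's iteration formula \cite{Bo,Ra}:
\begin{itemize}
\item $\ind c^k$ has the parity of $\ind c$ for odd $k$, and that of $\ind c^2$ for even $k$;
\item $\ind c$ differs by at most $m$ from the mean index $\lim_k\ind(c^k)/k$.
\end{itemize}

In this section and the next, $P\simeq\RR P^n$ is the quotient of the standard sphere $X$ by a smooth free involution $h$. It carries a bumpy Finsler metric \emph{with finitely many prime closed geodesics}. We write $\La_+$ and $\La_-$ for the spaces of contractible and non-contractible loops in $P$.

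\subsection{Antiperiodic loops}

Let $A$ be the space of curves $\ga:\RR\to X$ with $\ga(s+1)=h\ga(s)$. It is a double cover of $\La_-$, and the isometry group $O(2)$ of $\RR/2\Z$ acts on it. The critical $SO(2)$-orbits in $A$ are the non-contractible closed geodesics of $P$. They have stabilizers of odd order. So each of them contributes one class to $SO(2)$-equivariant Morse theory, in the degree of its index, both over $\F$ and over $\Q$.

The generator of $H^1(P)$ is nonzero on every loop in $\La_-$. The Leray--Hirsch theorem therefore gives isomorphisms, natural in $t\le\infty$,
\begin{equation}\label{eq:LH}
H^*(\La_-^t)\cong H^*_{SO(2)}(A^t)\otimes H^*(S^1).
\end{equation}

Set $R=H^*_{O(2)}(A)$ and $\bR=H^*_{SO(2)}(A)$. Write $H^*(BO(2))=\F[w,v]$, with $w=a+b$ and $v=ab$ in terms of Stiefel--Whitney roots. For any $O(2)$-space there is an exact Gysin sequence
$$\cdots\to H^d_{SO(2)}\xrightarrow{\ \tr\ }H^d_{O(2)}\xrightarrow{\ w\ }H^{d+1}_{O(2)}\to H^{d+1}_{SO(2)}\to\cdots,$$
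in which the transfer $\tr$ is linear over $H^*_{O(2)}$. Let $p_k=(a^{k+1}+b^{k+1})/(a+b)$. The cohomology of the Grassmannian of planes in $\RR^{n+1}$ is
$$G=\F[w,v]/(p_n,p_{n+1}).$$
As $n$ is odd, we have $p_n=w\xi$ for a polynomial $\xi$ of degree $m$, and $p_{n+1}\equiv v^N$ modulo $w$. It follows that $G/wG=\F[v]/(v^N)$, and that the kernel of $w$ on $G$ is $\xi G$, with basis $\xi,\xi v,\dots,\xi v^{N-1}$. The last of these classes spans the top degree $2m$ of $G$.

\begin{lem}\label{lem:A}
\begin{enumerate}[(i)]
\item The subalgebra of $R$ generated by $w$ and $v$ is $G$, and $R^d=G^d$ for $d<2m$.
\item $\bR$ is a free $\F[v]/(v^N)$-module with one generator in each of the degrees $0,m,2m,\dots$. The generator $\zeta$ of degree $m$ satisfies $\tr\zeta=\xi$.
\item For $2m<d<3m$, the restriction $R^d\to\bR^d$ is onto, so $\tr(\bR^d)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may compute with the round $\RR P^n$. The critical manifolds in $A$ are Stiefel manifolds $V_2(\RR^{n+1})$, of indices $0,2m,4m,\dots$. On the first one $O(2)$ acts freely, with quotient the Grassmannian. So $R\to G$ is onto, and is injective in degrees less than $2m$. This range contains $p_n$ and $p_{n+1}$, which gives (i).

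The $SO(2)$-equivariant cohomology of each critical manifold is that of the oriented Grassmannian. By the Gysin sequence it is free over $\F[v]/(v^N)$ on $1$ and a class $\zeta$ with $\tr \zeta=\xi$. All these classes have even degree, so there is no cancellation, and (ii) follows. The $O(2)$-equivariant Thom class of the second critical manifold extends to a class $\theta\in R^{2m}$, as the third has index $4m$. The classes $v^j\theta$ span $\bR$ in the range of (iii).
\end{proof}

We write $b_d=\dim\bR^d$. This number is $0$ for odd $d$, is $2$ when $d$ is a positive multiple of $m$, and is $1$ for all other even $d\ge0$. The same computation gives the same Betti numbers over $\Q$.

\subsection{A Smith inequality}

Let $j_\pm(t)$ be the dimension of the cokernel of $H^*(\La_\pm)\to H^*(\La_\pm^t)$. It counts the homology classes that are present at level $t$ and die later.

\begin{lem}\label{lem:smith}
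For almost all $t>0$, we have $j_+(2t)\ge j_+(t)+j_-(t)$.
\end{lem}

\begin{proof}
Let $\rho$ be the rotation of loops by $\frac12$, and let $x$ generate $H^1(B\Z/2)$. The fixed set of $\rho$ in $Y=\La_+^{2t}$ is $\La_+^t\sqcup\La_-^t$.

We first note that $H^*_\rho(\La_+)\to H^*(\La_+)$ is onto. This can be checked for the round $\RR P^n$, whose energy is perfect over $\F$ \cite{Z1}. There, all the critical manifolds in $Y$ lie in $Y^\rho$, and they are exactly the critical manifolds of $Y^\rho$. So $Y$ and $Y^\rho$ have the same total Betti number, and $H^*_\rho(Y)\to H^*(Y)$ is onto by Smith theory. Letting $t\to\infty$ proves the claim.

Now let $Q$ be the cokernel of $H_\rho^*(\La_+)\to H_\rho^*(Y)$ for the given metric. Since $H_\rho^*(Y)/x$ injects into $H^*(Y)$, the claim shows that $Q/xQ$ injects into the cokernel of $H^*(\La_+)\to H^*(Y)$. So the rank of $Q$ over $\F[x]$ is at most $j_+(2t)$.

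For a regular value $2t$, the space $Y$ is equivariantly equivalent to a finite complex. The localization theorem then identifies $H_\rho^*(Y)[x^{-1}]$ with $H^*(Y^\rho)[x^{\pm1}]$. The image of $H^*_\rho(\La_+)$ lies in the submodule generated by the image of $H^*(\La_+\sqcup\La_-)$. So the rank of $Q$ is at least $j_+(t)+j_-(t)$.
\end{proof}

We also need the following estimate, which is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:tame}
There are constants $\alpha,C>0$ such that, for $Y=\La_+$ and $Y=\La_-$:
\begin{enumerate}[(i)]
\item a class in $H_*(Y^t)$ that vanishes in $Y$ vanishes in $Y^{t+C}$;
\item the critical level of a nonzero class in $H_d(Y)$ is within $C$ of $d/\alpha$.
\end{enumerate}
\end{prop}

From now on we rescale the metric so that $\alpha=1$.

\begin{prop}\label{prop:perfect}
Every non-contractible closed geodesic $c$ of $P$ has even index. Consequently $\bR\to H^*_{SO(2)}(A^t)$ is onto for all $t$, and there are exactly $b_d$ such geodesics of index $d$. The mean index of $c$ is equal to its length, so that
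\begin{equation}\label{eq:H}
|\ind c-\len c|\le m.
\end{equation}
\end{prop}

\begin{proof}
The number of closed geodesics with length in $[t-C,t]$ is bounded independently of $t$. So $j_+$ is bounded, by Proposition~\ref{prop:tame}(i). Iterating Lemma~\ref{lem:smith} gives
$$\int_1^{2^k}j_-(t)\,\frac{dt}t\ \le\ \int_1^2j_+(2^kt)\,\frac{dt}t,$$
so the left-hand side is bounded as $k\to\infty$.

Suppose that a non-contractible $c$ has odd index. Then so do its odd iterates. Let $s=\len c^{2k+1}$. If $j_-$ vanished just below and just above $s$, then by \eqref{eq:LH} the equivariant cohomology of both sublevel sets would be a quotient of $\bR$. Their relative equivariant cohomology would then be concentrated in even degrees, which is false. So $j_-\ge1$ on one of the two intervals of regular values adjacent to $s$.

The critical values form finitely many arithmetic progressions. Modulo the step of any one of them, the sequence $(2k+1)\len c$ either takes finitely many values or is equidistributed. So there is $\delta>0$ such that both adjacent intervals are longer than $\delta$, for a set of $k$ of lower density at least $\frac12$. The integral above then diverges, a contradiction.

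Thus all indices are even and there is no cancellation. By \eqref{eq:LH}, each odd iterate of $c$ creates a nonzero class in $H_*(\La_-)$, whose degree is its index and whose critical level is its length. Proposition~\ref{prop:tame}(ii) now identifies the mean index.
\end{proof}

\section{Almost reversible metrics}\label{sec:rev}

In this section, ``geodesic'' means a non-contractible closed geodesic of $P$. We set $\la=1+\frac1{150n^2}$ and $\mu=\la^{n^2+2}$. For $n\ge13$ we have $\mu<1.007$.

\begin{prop}\label{prop:rev}
Suppose that $n\ge13$ and that the reversibility is at most $\la$. Then there are $n+1$ prime geodesics of index at most $4m$.
\end{prop}

The reversal $r\ga(s)=\ga(-s)$ does not preserve $A^t$. We use instead the $O(2)$-spaces $S^t=A^t\cap rA^t$, which satisfy
$$S^t\subset A^t\subset S^{\la t}.$$
Let $I_t$ be the kernel of $R\to H^*_{O(2)}(S^t)$. These ideals decrease as $t$ increases.

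\begin{lem}\label{lem:step}
If $y\in R$ and $wy\in I_{\la t}$, then $y\in I_t+\tr(\bR)$.
\end{lem}

\begin{proof}
On $S^{\la t}$, the class $y$ is the transfer of some class $\eta$. By Proposition~\ref{prop:perfect}, the restriction of $\eta$ to $A^t$ extends to a class $\bar\eta\in\bR$. Then $y=\tr\bar\eta$ on $S^t$.
\end{proof}

\begin{lem}\label{lem:climb}
There are at most $n+2$ geodesics of length less than $2m/\mu$, and they have index at most $2m$.
\end{lem}

\begin{proof}
Since $b_0+\dots+b_{2m}=n+2$, it is enough to prove the second statement. By \eqref{eq:H}, a geodesic of index at least $3m$ has length at least $2m$. Suppose that there is one of length less than $t$ and of index $d$, with $2m<d<3m$. By Lemma~\ref{lem:A}(iii), some $y\in R^d$ is nonzero on $A^t$, so $y\notin I_{\la t}$.

Let $k$ be maximal with $w^ky\notin I_{\la^{k+1}t}$. We have $k\le2m$, because $w^{2m+1}=0$ in $G$. By Lemma~\ref{lem:step}, $w^ky$ agrees on $S^{\la^{k+1}t}$ with $\tr\eta$ for some $\eta\in\bR$. This class $\eta$ has degree at least $3m$ by Lemma~\ref{lem:A}(iii), and it is nonzero on $A^{\la^{k+1}t}$. Hence $2m<\la^{2m+1}t\le\mu t$.
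\end{proof}

Let $J_s=I_s\cap G$. Call $s$ \emph{stable} if $J_s=J_{\la s}\ne G$. Let $\ell$ be the least length of a geodesic. Since $\dim G\le n^2$, for every $t\ge\ell$ there is a stable $s$ with $\la t<s\le\mu t$. For stable $s$, let $i(s)\in\{1,\dots,N\}$ be the least $i$ such that $v^i\in J_s+wG$.

\begin{lem}\label{lem:stable}
Let $s$ be stable and $i=i(s)$.
\begin{enumerate}[(i)]
\item Either $i=N$ and $J_s=0$; or $i=1$ and $J_s=(v)$; or $i=N-1$ and $J_s$ is generated by a polynomial of degree $m$ that is not divisible by $v$.
\item There are at least $2i$ geodesics of length less than $s$, and one of them has index $m+2i-2$.
\item The class $v^i$ vanishes in $H^*_{SO(2)}(A^{s/\la})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J\subset\F[w,v]$ be the preimage of $J_s$. Choose a homogeneous $f\in J$ with $f\equiv v^i$ modulo $w$, taking $f=p_{n+1}$ if $i=N$. Part (iii) follows from $A^{s/\la}\subset S^s$.

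If $y$ is homogeneous and $wy\in J$, then $y\in J+(\xi)$. In degrees less than $2m$, this follows from stability, Lemma~\ref{lem:step} and Lemma~\ref{lem:A}(i). In higher degrees it holds because $\xi G$ contains $G^{2m}$. Every element of $J$ is a multiple of $f$ plus a multiple of $w$. So induction on the degree gives
$$J=(f,w\xi)=(f,p_n).$$

Suppose $i<N$. As $p_{n+1}\in J$, the polynomial $f$ divides $p_{n+1}$ or $p_{n+1}+wp_n=vp_{n-1}$. Over $\overline{\mathbb F}_2$, both are products of distinct linear forms in $a,b$, none of which is $a+b$. If $f\ne v$, then $f$ therefore has a simple factor $a+\omega b$ with $\omega\ne0,1$. The derivation $\Sq^1$ sends this factor to $a^2+\omega b^2$, which is nonzero where $a=\omega b\ne0$. So $f$ does not divide $\Sq^1f$. But $\Sq^1f$ lies in $J$ and has degree $2i+1\le n$. It follows that $2i+1=n$ and $\Sq^1f\equiv p_n$ modulo $f$. If $v$ divided $f$, it would divide $\Sq^1f$ and hence $p_n$, whereas $p_n\equiv w^n$ modulo $v$. This proves (i).

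The polynomials $f$ and $\xi$ are coprime, because $J$ has finite codimension. If $\xi v^{i-1}$ were in $(f,w\xi)$, we would get $v^{i-1}\in(f,w)$, which is false. So $\tr(\zeta v^j)=\xi v^j$ is nonzero on $S^s$ for $j<i$. The classes $\zeta v^j$ and $v^j$, for $j<i$, are thus nonzero on $A^s$. They have distinct degrees, except possibly for $\zeta$ and $v^{N-1}$, which are distinguished by the transfer. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rev}]
We will find $n+1$ geodesics of length less than $3\ell$. Such geodesics are prime. By \eqref{eq:H} we have $\ell\le m$, so they have index at most $4m$.

\smallskip
\noindent\emph{Case 1: no stable $s$ has $i(s)=1$.} Lemma~\ref{lem:stable}, applied to a stable $s\le\mu\ell$, gives a geodesic of index at least $2m-2$ and of length less than $\mu\ell$. So $\mu\ell>m-2$ by \eqref{eq:H}. The geodesics of index $m$ have length at most $2m$, so $v^{N-1}$ is nonzero on $A^t$ for $t>2m$. A stable $s$ with $2m\la<s\le2m\mu$ therefore has $i(s)=N$. This gives $n+1$ geodesics of length less than $2m\mu$, and $2m\mu<3(m-2)/\mu<3\ell$.

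\smallskip
\noindent\emph{Case 2: some stable $s_0$ has $i(s_0)=1$.} Let $\ell_2\le m+2$ be the length of the geodesic of index $2$. Choose a stable $s$ with $\la\ell_2<s\le\mu\ell_2$. Then $i(s)>1$ by Lemma~\ref{lem:stable}(iii). So $s>s_0$ and $J_s\subset J_{s_0}=(v)$, which excludes $i(s)=N-1$. Hence $i(s)=N$, and there are $n+1$ geodesics of length less than $\mu\ell_2$. We are done if $\mu\ell_2\le3\ell$.

Suppose that $\mu\ell_2>3\ell$. Since $m\ge12$, we have
$$5\mu\ell<\tfrac53\mu^2(m+2)<2m/\mu.$$
Lemma~\ref{lem:stable}(ii) gives two geodesics $x,x'$ of length less than $\mu\ell$, which are prime. On $A^{\ell_2}$ the class $v$ vanishes, so the equivariant cohomology of $A^{\ell_2}$ is a quotient of $\bR/v\bR$. By Lemmas~\ref{lem:climb} and~\ref{lem:A}(ii), at most three geodesics are then shorter than $\ell_2$. Applying this to $x,x',x^3,x'^3$ shows that $\ell_2<3\mu\ell$.

So the $n+1$ geodesics found above have length less than $3\mu^2\ell<5\ell$, and they do not include $x^5$ or $x'^5$. This makes $n+3$ geodesics of length less than $2m/\mu$, contradicting Lemma~\ref{lem:climb}.
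\end{proof}

\section{A family of short loops}\label{sec:short}

Let $\Ga=\Z/q$, where $q\ge4$ is a power of $2$, and let $h=q/2\in\Ga$. Let $M$ be h-cobordant to a lens space $L$ with fundamental group $\Ga$. By the h-cobordism theorem, its universal cover $X$ is the standard sphere. So Section~\ref{sec:perfect} applies to $P=X/h$. Write $\La_a$ for the component of $\La M$ corresponding to $a\in\Ga$.

In this section, $M$ carries a bumpy Finsler metric with finitely many prime closed geodesics, rescaled as before.

\subsection{Morse theory in the components $\La_g$}

\begin{lem}\label{lem:gen}
Every closed geodesic in $\La_-$ is $\Ga$-invariant. Every non-contractible prime closed geodesic $c$ of $M$ represents a generator of $\Ga$, and all its iterates have even index and satisfy \eqref{eq:H}.
\end{lem}

\begin{proof}
The group $\Ga$ acts trivially on $H^*_{SO(2)}(A;\Q)$. Indeed, this can be checked for $L$, where the action extends to a torus. By Proposition~\ref{prop:perfect}, the associated graded of this representation is the sum of the orientation lines of the negative spaces of the critical orbits. So $\Ga$ fixes every critical orbit and acts trivially on its orientation line.

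The geodesic $c$ has an iterate in $\La_h$, whose lift to $A$ is thus $\Ga$-invariant. Hence $c$ represents a generator of $\Ga$. This generator acts on the negative space of $c^{q/2}$ as the rotation by $2/q$. The $(-1)$-eigenspace of this rotation has dimension $\ind c^2-\ind c$, which must therefore be even. Also $\ind c^2\equiv\ind c^{q/2}\equiv0$ modulo $2$. So all iterates have even index. Finally, the mean index and the length are both multiplied by $k$ under $k$-fold iteration.
\end{proof}

Fix $g\ne0$ in $\Ga$. The fibration $\ev:\La_g\to M$ has fibre $\Omega S^n$. It has a section, since for $L$ one is given by the torus action. So the generator of $H^m(\Omega S^n)$ extends to a class $x\in H^m(\La_g)$, and
\begin{equation}\label{eq:LH2}
H^*(\La_g)=H^*(M)\oplus x\cdot H^*(M)\qquad\text{in degrees less than }2m.
\end{equation}
Let $y\in H_m(\La_g)$ be the image of the generator of $H_m(\Omega S^n)$.

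\begin{lem}\label{lem:cells}
There are $b_d$ closed geodesics of index $d$ in $\La_g$. The map $H_d(\La_g^t)\to H_d(\La_g)$ is injective for all $t$ and all $d\le n$.
\end{lem}

\begin{proof}
A degree $1$ map $M\to S^n$ induces an $S^1$-map $\La_g\to\La S^n$. This is a rational homology equivalence, because it is one on the bases and on the fibres of $\ev$. So the rational equivariant Betti numbers of $\La_g$ do not depend on $g$, and the case $g=h$ shows that they are the $b_d$. The first statement now follows from Lemma~\ref{lem:gen}.

Non-equivariantly, a geodesic of index $d$ contributes one cell of dimension $d$ and one of dimension $d+1$. By \eqref{eq:LH2}, $\dim H_d(\La_g)=b_d+b_{d-1}$ for $d\le n+1$. So there is no cancellation in this range.
\end{proof}

\subsection{Short loops and the coproduct}

The coproduct cuts a loop at the times when it returns to its basepoint, see \cite{GH,Wa}. For $a\ne0,g$ it has a component, with coefficients in $\Z$ or $\F$,
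$$\vee_a:H_d(\La_g)\longrightarrow H_{d-m}(\La_a\times\La_{g-a}).$$
This component is defined by intersecting with the locus of pairs $(\ga,s)$ such that a lift $\tilde\ga$ to $X$ satisfies $\tilde\ga(s)=a\cdot\tilde\ga(0)$. We need two properties.
\begin{enumerate}
\item[(V1)] If $\La_a^\eps$ is empty, then $\vee_a$ vanishes on every class coming from $\La_g^\eps$. Indeed, the locus is then empty.
\item[(V2)] $\vee_a y\ne0$. Indeed, $y$ is represented by a family of paths $S^m\times[0,1]\to X$ from a point $\tilde x$ to $g\tilde x$ that sweeps out $X$ with degree $1$. It passes through $a\tilde x$ an odd number of times.
\end{enumerate}
The \emph{degree} of $z\in H_n(\La_g;\Z)$ is the integer $d$ with $\ev_*z=d[M]$.

\begin{prop}\label{prop:short}
Let $0<\eps<\frac12$, and let $q$ be large in terms of $n,K,\eps$. Suppose that $P$ has $n+1$ non-contractible prime closed geodesics of index at most $K$. Then there are an element $g\in\Ga$ of order at least $32$, a class $z\in H_n(\La_g;\Z)$ of odd degree, and a set $E\subset\Ga$ containing $0$ and $g$, such that $|E|\le2\eps q$ and $\vee_az=0$ for all $a\notin E$.
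\end{prop}

\begin{proof}
By Lemma~\ref{lem:gen} and \eqref{eq:H}, the given geodesics cover distinct prime closed geodesics $c_0,\dots,c_n$ of $M$. These represent generators $g_i$ of $\Ga$, and $\len c_i\le2(K+m)/q$.

Let $\delta=\eps/(4K+4m)$. Cover $(\RR/\Z)^{n+1}$ by $\lceil1/\delta\rceil^{n+1}$ boxes of side $\delta$, and consider the $q$ points $(ag_i^{-1}/q)_i$ for $a\in\Ga$. For large $q$, some box contains $17$ of them. Taking differences, we find $g\in\Ga$ of order at least $32$, and nonzero integers $k_i$, with $k_ig_i=g$ and $|k_i|\le\delta q$. After replacing $g$ by $-g$ if necessary, at least $N$ of the $k_i$ are positive. The corresponding iterates $c_i^{k_i}$ lie in $Y=\La_g^\eps$.

By \eqref{eq:H}, all closed geodesics in $Y$ have index at most $m$. By Lemma~\ref{lem:cells}, only $N-1$ closed geodesics in $\La_g$ have index less than $m$. So the number $k$ of geodesics of index $m$ in $Y$ is positive, and $Y$ is equivalent to an $n$-dimensional complex with $k$ cells of dimension $n$. The groups $H_*^{S^1}(Y;\Q)$ lie in even degrees at most $m$, and have dimension $k$ in degree $m$. The Gysin sequence gives $H_n(Y;\Q)\cong\Q^k$. So all the $n$-cells are integral cycles. Let $z$ be one of them. Its reduction $\bar z$ modulo $2$ is nonzero in $H_n(\La_g)$, by Lemma~\ref{lem:cells}.

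Let $E$ consist of $0$, $g$, and all $a$ for which $\La_a^\eps$ is non-empty. By (V1), $\vee_az=0$ for $a\notin E$. For every nonzero $a\in E$, the component $\La_a$ contains a geodesic $c^j$ of length less than $\eps$, where $c$ is prime and non-contractible. The assignment $c^j\mapsto c^{(2j-1)q/2}$ is injective. Its values lie in $\La_h$ and have length less than $\eps q$, hence index less than $\eps q+m$. As $b_0=1$ and $b_d\le2$, with $b_d=0$ for odd $d$, we get $|E|\le\eps q+m+3\le2\eps q$.

Suppose finally that $z$ has even degree, so that $\ev_*\bar z=0$. Let $e$ generate $H^1(M)$. By \eqref{eq:LH2}, the class $\bar z$ pairs non-trivially with $xe$. So $e\cap\bar z$ pairs non-trivially with $x$ and trivially with $H^m(M)$, that is, $e\cap\bar z=y$. Then $y$ comes from $Y$. For any $a\notin E$, this contradicts (V1) and (V2).
\end{proof}

\section{The trace of the torsion and the proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proof}

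\subsection{The coproduct of an h-cobordant manifold}

Write $\Z[\Ga]=\Z[t]/(t^q-1)$. Let $u$ be a unit that is fixed by $t\mapsto t^{-1}$. There is an h-cobordism with torsion $u$ from $L$ to a manifold $M_u$. By the duality theorem for h-cobordisms, the resulting homotopy equivalence $f:L\to M_u$ has torsion $u^{\pm2}$ \cite[\S\S10--11]{Mi}.

As $\pi_2(M_u)=0$, evaluation identifies $H_1(\La_a;\Z)$ with $\Ga$ for each $a$. Under this identification, the Dennis trace is the logarithmic derivative, see \cite{Na}. So if we write
$$t\,u'(t)/u(t)=\sum_{a\in\Ga}\kappa_u(a)\,t^a\in(\Z/q)[\Ga],$$
then the component of $T_f$ in $\La_a$ is $\pm2\kappa_u(a)$ for $a\ne0$. Note that $\kappa_u(-a)=-\kappa_u(a)$. From now on we regard $\kappa_u$ as a function $\Ga\to\F$, which is thus even.

For $z\in H_n(\La_g;\Z)$ and $a\ne0,g$, define $\phi_a(z)\in\Z/4$ as the image of $\vee_az$ under
$$H_1(\La_a\times\La_{g-a};\Z)\to H_1(\La_a;\Z)=\Ga\to\Z/4.$$
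We use $f$ to identify the loop homologies of $L$ and $M_u$.

\begin{lem}\label{lem:phi}
If $z$ has odd degree, then
$$\phi_a^{M_u}(z)=\phi_a^L(z)+2\big(\kappa_u(a)+\kappa_u(a-g)\big)\in\Z/4.$$
\end{lem}

\begin{proof}
Each term on the right of \eqref{eq:naef} is obtained by intersecting the basepoints of $T_f$ with those of $z$, and then concatenating. The basepoints of the resulting $1$-cycle represent those of $T_f$, multiplied by $\pm\deg z$. The first term contributes to $\La_a\times\La_{g-a}$ through the component of $T_f$ in $\La_a$. The second contributes through its component in $\La_{a-g}$. Since $T_f$ is divisible by $2$, signs and odd factors disappear modulo $4$.
\end{proof}

\begin{lem}\label{lem:units}
The functions $\kappa_u:\Ga\to\F$ take at least $2^{q/4-1}$ different values as $u$ varies.
\end{lem}

\begin{proof}
We use units of the type introduced by Hoechsmann. Let $\nu=t^{-1}+1+t$. For odd $i$, let $\sigma_i$ be the automorphism $t\mapsto t^i$, and set $u_i=\sigma_i(\nu)/\nu\in\Q[\Ga]$. We may choose the integer $i$ prime to $3$ within its class modulo $q$, and then $u_i$ is a Laurent polynomial. So $u_i\in\Z[\Ga]$. It is a unit, with inverse $\sigma_i(u_j)$ where $ij\equiv1$.

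In $\F[\Ga]$, the element $\nu$ has an inverse $\beta$, and $t\nu'/\nu=1+\beta$. Hence $\kappa_{u_i}=\sigma_i(\beta)+\beta$. Let $U\subset(\Z/q)^\times$ be the group of residues congruent to $1$ modulo $4$. It is a $2$-group of order $q/4$. Restricting the coefficients of $\beta$ to $U$ gives an element $\beta_U\in\F[U]$.

The augmentation of $\beta_U$ is the coefficient of $t$ in the image of $\beta$ in $\F[t]/(t^4-1)$. In that ring $\nu^2=1$, so this coefficient is $1$. As $\F[U]$ is local, $\beta_U$ is a unit, and its translates are linearly independent. These translates are the restrictions of the $\sigma_i(\beta)$ for $i\in U$. So the $\kappa_{u_i}$, for $1\ne i\in U$, are linearly independent. Since $\kappa_{uu'}=\kappa_u+\kappa_{u'}$, the lemma follows.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $\eps>0$ so small that $\sum_{j\le2\eps q}\binom qj2^j\le2^{q/32}$ for all large $q$. Call $u$ \emph{exceptional} if $M_u$ carries a bumpy Finsler metric with finitely many prime closed geodesics, for which $P$ has $n+1$ non-contractible prime closed geodesics of index at most $K$.

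If $u$ is exceptional, take $g$, $z$ and $E$ as in Proposition~\ref{prop:short}. Lemma~\ref{lem:phi} gives
$$2\big(\kappa_u(a)+\kappa_u(a-g)\big)=\phi^L_a(z)\qquad\text{for all }a\notin E.$$
So $\kappa_u$ is determined by the following data.
\begin{itemize}
\item The element $g$. There are at most $q$ choices.
\item The image of $z$ in $H_n(\La_gL;\Z)\otimes\Z/4$. There are at most $16$ choices, by \eqref{eq:LH2}.
\item The set $E$, and the values of $\kappa_u(a)+\kappa_u(a-g)$ on it. There are at most $2^{q/32}$ choices.
\item One value of $\kappa_u$ on each coset of $\langle g\rangle$. There are at most $2^{q/32}$ choices.
\end{itemize}
Thus at most $16q\cdot2^{q/16}$ functions $\kappa_u$ come from exceptional units. For large $q$, Lemma~\ref{lem:units} provides a unit $u$ whose function is not among them.

Let $u_0$ be one of the units $u_i$ with $1\ne i\in U$. It has infinite order in the torsion-free group $\mathrm{Wh}(\Ga)$. The units $uu_0^{2k}$, for $k\in\Z$, all have the same function as $u$, so none of them is exceptional. The Reidemeister torsions of the corresponding manifolds are pairwise distinct \cite[\S12]{Mi}. As Reidemeister torsion is a topological invariant, up to the finitely many automorphisms of $\Ga$, these manifolds represent infinitely many homeomorphism types.
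\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $M$ as in Theorem~\ref{thm:B}, with $K=4m$. Suppose that a bumpy metric of reversibility at most $\la$ on $M$ has finitely many prime closed geodesics. Then so does its lift to $P$. Proposition~\ref{prop:rev} verifies the hypothesis of Theorem~\ref{thm:B}, and we reach a contradiction.
\end{proof}

\begin{rem}
The proof shows that the examples are typical. Among the functions $\kappa_u$, the proportion that come from exceptional units is at most $32q\cdot2^{-3q/16}$. In particular, if one multiplies a random subset of the units $u_i$, $i\in U$, the resulting manifold satisfies the conclusion of Theorem~\ref{thm:A} with probability tending to $1$ as $q\to\infty$.
\end{rem}

\appendix

\section{Lifetimes in the length filtration}\label{app}

We prove Proposition~\ref{prop:tame}, starting with $\La=\La X$. In that case, part (ii) is the resonance theorem of Hingston and Rademacher \cite[Thm 1.1]{HR}. It holds for any Finsler metric on $S^n$, $n>2$, and for cohomology classes as well as homology classes. A bound as in part (i) for spheres appears in \cite{Hyp}. We recall the argument, which uses Rabinowitz Floer homology.

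Let $\widehat H^t_*$ be the Rabinowitz Floer homology of the unit cotangent bundle of $X$ in action less than $t$, and let $\widehat H_*$ be its limit. We use the following facts from \cite{CFO,CO,CHO}. The filtered comparison with loop space homology for Finsler metrics is in \cite{GX}.
\begin{enumerate}[(a)]
\item There are associative products $\widehat H_i^s\otimes\widehat H_j^t\to\widehat H_{i+j-n}^{s+t}$, compatible with increasing $s$ and $t$, and with a unit in $\widehat H_n^t$ for all $t>0$.
\item For regular $t>0$, we have $\widehat H_*^{-t}\cong H^{1-*}(\La,\La^t)$. As $\chi(X)=0$, there is also a natural exact sequence $0\to H_*(\La^t)\to\widehat H_*^t\to H^{1-*}(\La)\to0$.
\item The ring $\widehat H_*$ contains an invertible element $\Theta$ of degree $n+m$.
\end{enumerate}

Put $\tau=m/\alpha$. By (b) and the resonance theorem, there is a constant $C_1>0$ such that each power $\Theta^k$, $k\in\Z$, lifts to a class $\Theta_k\in\widehat H^{k\tau+C_1}$. By (b), the kernel of $\widehat H^s\to\widehat H$ is finite-dimensional for each $s>0$, so all of it dies at one finite level. In particular $\Theta_k\Theta_{-k}=1$ at a level independent of $k$.

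Let $z\in H_*(\La^t)$ vanish in $\La$, and choose $k$ with $0\le t-k\tau<\tau$. The class $\Theta_{-k}z$ lies in the kernel of $\widehat H^{\tau+C_1}\to\widehat H$. So it vanishes at a level independent of $z$. Multiplying by $\Theta_k$ shows that $z$ vanishes at level $t+C_2$, for a constant $C_2$. This proves (i) for $\La X$.

To pass to $P$, we note that (i) and (ii) together are equivalent to the following property of a filtered space, for some constant $C$:
\begin{equation}\label{eq:tame}
\begin{aligned}
&H_d(Y^t)\to H_d(Y^{t+C})\ \text{ is zero whenever } d>\alpha t+C,\\
&H_d(Y,Y^t)\to H_d(Y,Y^{t+C})\ \text{ is zero whenever } d<\alpha t-C.
\end{aligned}
\end{equation}
Both implications follow from the exact sequence of the pair $(Y,Y^t)$. After enlarging $C$, property \eqref{eq:tame} is preserved by suspensions, by extensions in long exact sequences, and by filtered retracts. It is also preserved by homotopy equivalences whose maps and homotopies raise the filtration by a bounded amount.

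The space $Z=S^n\times_{\Z/2}\La X$, where $\Z/2$ acts antipodally on $S^n$ and by $h$ on $X$, is filtered by the energy. The skeleta of $\RR P^n$ exhibit it as an iterated extension of the pairs $(D^k,S^{k-1})\times\La X$. So $Z$ satisfies \eqref{eq:tame}. The projection $Z\to\La X/h=\La_+$ is the sphere bundle of a vector bundle of rank $n+1$ pulled back from $P$. It therefore has a section, and $\La_+$ is a filtered retract of $Z$.

Finally, $\ev:\La_-\to P$ has a section, since it has one for $\RR P^n$. Concatenating with a smooth section, or with its reverse, gives inverse homotopy equivalences between $\La_+$ and $\La_-$. With the energy-minimizing parametrization of concatenation used in \cite{GH}, these maps and the homotopies between them raise the filtration by a bounded amount. So $\La_-$ satisfies \eqref{eq:tame} too. \qed

\end{document}
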